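\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cS{\mathcal{S}}
\def\ri{\mathrm{i}}
\def\id{\mathrm{id}}
\def\DC{\mathrm{DC}}
\def\ve{\varepsilon}
\def\supp{\operatorname{supp}}
\def\Rea{\operatorname{Re}}
\def\qed{\hfill$\Box$\par\medskip}
\title{\bf Cycles of Rotation Domains and \\ Topological Mixing on K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that the number of cycles of rotation domains of a K3 surface automorphism is not bounded by any function of its entropy, so that the Fatou--Shishikura inequality has no counterpart on K3 surfaces. For every $N$, the product of the three involutions of a suitable surface of degree $(2,2,2)$ has $N$ cycles of Herman rings with distinct periods. We also show that the two Green currents of any K3 surface automorphism of positive entropy have the same support. As a consequence, such a map is topologically mixing exactly when it has no rotation domain.
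\end{abstract}

\section{Introduction} \label{sec:intro}
Let $f:X\to X$ be an automorphism of a K3 surface with positive entropy $\log\lambda$. A point of $X$ belongs to the {\sl Fatou set} $\cF(f)$ if the forward iterates of $f$ are equicontinuous near it, and to the {\sl Julia set} $\cJ(f)$ otherwise. A nonzero holomorphic $2$-form $\eta$ on $X$ satisfies $f^*\eta=\delta\eta$ with $|\delta|=1$. Hence $f$ preserves the volume $\eta\wedge\overline\eta$, and each component $U$ of $\cF(f)$ has a finite period $p$. By Bedford and Kim \cite[\S1]{BK}, the iterates of $f^p|_U$ are dense in a compact abelian Lie group $\cG(U)$ of automorphisms of $U$, whose dimension is $1$ or $2$. One calls $U$ a {\sl rotation domain}, this dimension its {\sl rank}, and $\{U,f(U),\dots,f^{p-1}(U)\}$ its {\sl cycle}. We say that $U$ is a {\sl Herman ring} if it has rank $2$ and is biholomorphic to a Reinhardt domain in $(\bC^\times)^2$ in such a way that $\cG(U)$ becomes the standard torus.

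The first rotation domains on K3 surfaces were the Siegel disks of McMullen \cite{McMullen}. Further ones were found by Oguiso \cite{Oguiso} and by Iwasaki and Takada \cite{IT}. Iwasaki \cite{Iwasaki} obtained domains of rank $1$, and maps with several cycles of rotation domains. One of his maps has centers of periods $1,3,7,12,14$, besides a domain around its $(-2)$-curves. These surfaces are non-projective. The multipliers of the centers are found from fixed point formulas, a method that needs periodic orbits to be scarce. On the projective side, Cao \cite{Cao} recently answered a question of McMullen by constructing a map with two invariant Fatou components, each containing a product of annuli on which the map is a rotation. An earlier example of this kind for a birational map is due to Moncet \cite{Moncet2}.

In one variable, a rational map of entropy $\log d$ has at most $2d-2$ cycles of periodic Fatou components, by the Fatou--Shishikura inequality \cite{Shishikura}. It is topologically mixing when its Fatou set is empty. This suggests two basic questions.
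\begin{problem} \label{prob}
{\rm (1) Is the number of cycles of rotation domains of a K3 surface automorphism bounded in terms of its entropy? (2) Are rotation domains the only obstruction to the existence of a dense orbit?}
\end{problem}

We answer both. A {\sl Wehler surface} is a smooth surface of degree $(2,2,2)$ in $(\bP^1)^3$. It is a K3 surface with three involutions $\sigma_x,\sigma_y,\sigma_z$, each of which exchanges the two roots of the equation in the variable indicated. A very general Wehler surface has Picard number $3$, and on it
\begin{equation} \label{eqn:f}
f=\sigma_z\circ\sigma_y\circ\sigma_x
\end{equation}
has entropy $\log(9+4\sqrt5)$; see \cite{Cantat}. The answer to question (1) is negative already in this family.
\begin{theorem} \label{thm:main1}
For every $N\ge1$ there is a Wehler surface of Picard number $3$ on which the map \eqref{eqn:f} has entropy $\log(9+4\sqrt5)$ and has Herman rings $U_1,\dots,U_N$ such that $U_k$ has exact period $8k+10$. In particular they lie in $N$ distinct cycles. The equations of such surfaces fill a set of positive measure in a real analytic submanifold of real codimension $4$ in the space of all equations of degree $(2,2,2)$.
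\end{theorem}

The answer to question (2) is affirmative. Let $T^\pm$ be the Green currents of $f$, and $E$ the union of the finitely many curves orthogonal to their classes; see \S\ref{sec:green}.
\begin{theorem} \label{thm:main2}
Let $f$ be an automorphism of positive entropy on a K3 surface $X$, projective or not.
\begin{enumerate}
\item[$(1)$] The currents $T^+$ and $T^-$ have the same support $K$, and $K\subset\cJ(f)\subset K\cup E$.
\item[$(2)$] If open sets $V,W\subset X$ both meet $K$, then $f^n(V)\cap W\ne\emptyset$ for all large $n$.
\item[$(3)$] The following are equivalent: $f$ has no rotation domain; $f$ is topologically mixing; $f$ has a dense orbit.
\end{enumerate}
\end{theorem}

The support of $T^++T^-$ was compared with the two-sided Fatou set by Dinh and Sibony \cite{DS} and Moncet \cite{Moncet1}; see also \cite[\S9.4]{CD}. Our proof follows their use of entire curves, but treats each current separately. Assertion (1) is a compact analogue of the equality $\operatorname{int}K^+=\operatorname{int}K^-$ of Friedland and Milnor \cite{FM} for volume preserving H\'enon maps. We do not decide whether a single K3 surface automorphism can have infinitely many cycles of rotation domains, nor whether one that is not a Kummer example can have none.

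Theorem \ref{thm:main2} is proved in \S\ref{sec:green}, together with a criterion that identifies a Herman ring and its period. Like the constructions in \cite{Cao,Moncet2}, the proof of Theorem \ref{thm:main1} linearizes a small perturbation of a rotation. Two new difficulties arise. First, one needs arbitrarily many nearly periodic tori within one family. In \S\ref{sec:deg} we obtain them from a degeneration whose tropical limit, in the spirit of Filip \cite{Filip}, contains a piecewise translation with arbitrarily long periodic orbits. Secondly, each torus imposes two complex conditions on its rotation vector, while the family has only $17$ moduli. In \S\ref{sec:lin} we express these conditions by a quantity that is exactly additive along orbits. In \S\ref{sec:pc} this reduces all $2N$ conditions to conditions on four functions.

Throughout, $\ri=\sqrt{-1}$.

\section{Green Currents and Julia Sets} \label{sec:green}
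Let $f$ be as in Theorem \ref{thm:main2}. By Cantat \cite{Cantat} and Dinh and Sibony \cite{DS} (see also \cite[Theorem 4.7]{Tosatti}), there are closed positive $(1,1)$-currents $T^\pm$ with continuous local potentials and nef classes such that
$$
f^*T^\pm=\lambda^{\pm1}T^\pm,\qquad [T^\pm]^2=0,\qquad [T^+]\cdot[T^-]=1,
$$
and $T^\pm$ is the only closed positive current in its class. For every smooth closed $(1,1)$-form $\alpha$,
\begin{equation} \label{eqn:conv}
\lambda^{-n}(f^{\pm n})^*\alpha\ \longrightarrow\ ([\alpha]\cdot[T^\mp])\,T^\pm\qquad(n\to\infty).
\end{equation}

Let $E$ be the union of the curves orthogonal to $\Theta:=[T^+]+[T^-]$. They are orthogonal to both $[T^\pm]$, so $f(E)=E$. As $\Theta^2>0$, the Hodge index theorem shows that $E$ is a negative definite configuration of $(-2)$-curves $E_i$, possibly empty. Let $\pi:X\to X_0$ contract its components to Kleinian singularities.

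Choose $D=\sum a_iE_i$ with all $a_i>0$ and $D\cdot E_i<0$. The K\"ahler cone of $X$ is cut out of the positive cone by the locally finite walls of the $(-2)$-curves \cite[Chapter 8]{Huybrechts}. So for small $\ve>0$ the class $\Theta-\ve D$ contains a K\"ahler form $\kappa$, and
\begin{equation} \label{eqn:u}
\kappa+\ve[D]=T^++T^-+dd^cu .
\end{equation}
Here $u:X\to[-\infty,\infty)$ is continuous and equals $-\infty$ exactly on $E$. In particular $u$ is bounded above and descends to $X_0$.

\subsection{Supports and Mixing}
\begin{proposition} \label{prop:fatou}
We have $X\setminus(E\cup\supp T^+)\subset\cF(f)\subset X\setminus\supp T^+$.
\end{proposition}
{\it Proof}.
The forms $(f^n)^*\kappa$ are locally bounded on $\cF(f)$, so \eqref{eqn:conv} gives the second inclusion. For the first, let $B$ be a small ball disjoint from $E\cup\supp T^+$, on which $T^-=dd^cu^-$ with $u^-$ bounded. Since $f^n(B)$ avoids $E$, equation \eqref{eqn:u} gives
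\begin{equation} \label{eqn:un}
(f^n)^*\kappa=dd^c(u\circ f^n+\lambda^{-n}u^-)\qquad\mbox{on }B.
\end{equation}

{\bf Claim 1}. The maps $\pi\circ f^n:B\to X_0$, $n\ge0$, form a normal family.

Otherwise the Brody--Zalcman reparametrization \cite[\S3.6]{Kobayashi} gives $n_j\to\infty$ and affine maps $l_j$ of larger and larger disks into $B$ such that $\pi\circ f^{n_j}\circ l_j$ converges to a nonconstant holomorphic map $\xi:\bC\to X_0$. The set $Z:=\xi^{-1}(\pi(E))$ is discrete. On $\bC\setminus Z$ the convergence takes place in $X\setminus E$, and \eqref{eqn:un} yields $dd^c(u\circ\xi)=\xi^*\kappa$ there. Thus $u\circ\xi$ is a nonconstant subharmonic function on $\bC\setminus Z$ that is bounded above. It extends subharmonically to $\bC$, contradicting Liouville's theorem.

{\bf Claim 2}. Any limit $g=\lim\pi\circ f^{n_j}$ on $B$ avoids $\pi(E)$.

Suppose that $g(b)\in\pi(E)$. A neighborhood of $g(b)$ has the form $B_0/\Gamma$, where $B_0\subset\bC^2$ is a ball about $0$ and $\Gamma\subset\mathrm{SU}(2)$ is a finite group, acting freely off $0$. On a small ball about $b$, the maps $\pi\circ f^{n_j}$ take values in $(B_0\setminus\{0\})/\Gamma$ for large $j$. They lift to maps $\phi_j$ with values in $B_0\setminus\{0\}$, and a subsequence converges to a map $\phi$ with $\phi(b)=0$.

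The form $\eta$ lifts to $B_0\setminus\{0\}$ and extends to a holomorphic $2$-form $\tilde\eta$ on $B_0$. From $\phi_j^*\tilde\eta=\delta^{n_j}\eta$ we see that $\phi^*\tilde\eta$ does not vanish at $b$. So $\phi$ is a local biholomorphism at $b$, and $\phi_j$ must take the value $0$ for large $j$. This contradiction proves Claim 2.

The two claims show that $\{f^n|_B\}$ is normal as a family of maps into $X$. \qed

The next lemma is a version of a convergence theorem of Bedford and Smillie \cite{BS}; compare \cite{Cantat}. We include the short proof.
\begin{lemma} \label{lem:cut}
For every smooth function $\psi\ge0$ on $X$, the forms $S_n:=\lambda^{-n}(f^n)^*(\psi\kappa)$ converge to $c\,T^+$, where $c=\int_X\psi\,\kappa\wedge T^-$.
\end{lemma}
{\it Proof}.
The $S_n$ are positive and have bounded mass. For a smooth $1$-form $\beta$, the Cauchy--Schwarz inequality with respect to $(f^n)^*\kappa$ gives
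$$
\Big|\int_X dS_n\wedge\beta\Big|\le C\lambda^{-n}\Big(\int_X(f^n)^*\kappa^2\Big)^{1/2}\Big(\int_X(f^n)^*\kappa\wedge\kappa\Big)^{1/2}=O(\lambda^{-n/2}).
$$
Hence every limit $S$ is closed and positive. For a closed $(1,1)$-form $\alpha$, formula \eqref{eqn:conv} gives
$$
\int_XS_n\wedge\alpha=\int_X\psi\kappa\wedge\lambda^{-n}(f^{-n})^*\alpha\ \longrightarrow\ c\,[T^+]\cdot[\alpha].
$$
So $[S]=c[T^+]$, and $S=cT^+$ by uniqueness. \qed

{\it Proof of Theorem $\ref{thm:main2}$}.
The compact group $\cG(U)$ contains the negative powers of $f^p|_U$, so $\cF(f)\subset\cF(f^{-1})$. By symmetry the two sets are equal. Proposition \ref{prop:fatou}, applied to $f$ and to $f^{-1}$, now gives $\supp T^\pm\subset\cJ(f)$ and
$$
\supp T^+\setminus E=\cJ(f)\setminus E=\supp T^-\setminus E.
$$
A current with continuous potentials puts no mass on a curve. So both supports equal the closure of $\cJ(f)\setminus E$, which proves (1).

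For (2), take smooth functions $\chi,\psi\ge0$ supported in $V,W$ respectively, each positive at some point of $K$. By Lemma \ref{lem:cut},
$$
\lambda^{-n}\int_X\chi\,(\psi\circ f^n)\,(f^n)^*\kappa\wedge\kappa\ \longrightarrow\ \int_X\chi\,\kappa\wedge T^+\cdot\int_X\psi\,\kappa\wedge T^->0 .
$$
Hence $V\cap f^{-n}(W)\neq\emptyset$ for all large $n$.

If $\cF(f)$ is empty, then $K=X$ and $f$ is mixing by (2). A mixing map has a dense orbit by Baire's theorem. Finally, a dense orbit would meet every rotation domain $U$, whereas an orbit that meets $U$ lies in finitely many tori of dimension at most $2$. This proves (3). \qed

\subsection{Herman Rings and Their Periods}
We use logarithmic coordinates $w=(w_1,w_2)$ on $(\bC^\times)^2=\bC^2/(2\pi\ri\bZ)^2$, and the maximum norm on $\bC^2$. Put
$$
A_r:=\{|\Rea w|<r\},\qquad\bT:=\{\Rea w=0\},\qquad R_\theta(w):=w+2\pi\ri\theta\quad(\theta\in\bR^2).
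$$
\begin{proposition} \label{prop:ring}
Suppose that $E=\emptyset$ and $(f^p)^*\eta=\eta$. Let $H:A_r\to X$ be a holomorphic embedding with $f^p\circ H=H\circ R_\theta$, where $1,\theta_1,\theta_2$ are linearly independent over $\bQ$. Suppose that $\Sigma:=H(\bT)$ is disjoint from $f^n(\Sigma)$ for $0<n<p$. Then $\Sigma$ lies in a Herman ring of exact period $p$.
\end{proposition}
{\it Proof}.
The image of $H$ lies in a Fatou component $U$, whose period $m$ divides $p$. We first show that $U$ is Stein. By Theorem \ref{thm:main2}, $U$ is a component of $X\setminus\supp T^+$. The complement of the support of a closed positive $(1,1)$-current is locally pseudoconvex \cite{FS}. By the theorem of Takeuchi and Elencwajg \cite{Elencwajg}, the $\kappa$-distance $d_U$ to $\partial U$ therefore satisfies $dd^c(-\log d_U)\ge-C\kappa$ in $U$ near $\partial U$, for some $C>0$. In \eqref{eqn:u} the function $u$ is now bounded, and $dd^cu=\kappa$ on $U$. For large $c$, the function $\max(-\log d_U,c)+(C+1)u$ is thus a continuous strictly plurisubharmonic exhaustion of $U$. So $U$ is Stein.

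Let $\cG\subset\cG(U)$ be the closure of the group generated by $f^p|_U$. By the identity theorem, restriction to $H(A_r)$ identifies $\cG$ with the $2$-torus of all rotations of $A_r$. Barrett, Bedford and Dadok \cite{BBD} proved that a connected Stein $n$-manifold with an effective action of the $n$-torus by automorphisms is equivariantly biholomorphic to a Reinhardt domain in $\bC^n$, up to an automorphism of the torus. Let $(z_1,z_2)$ be the resulting coordinates on $U$. The form $\eta$ is $\cG$-invariant, so it is a nonzero multiple of $dz_1\wedge dz_2/(z_1z_2)$. Hence $U\subset(\bC^\times)^2$.

The map $f^m|_U$ commutes with $\cG$, so it has the form $(z_1,z_2)\mapsto(b_1z_1,b_2z_2)$. One of its powers is $f^p|_U$, so $|b_1|=|b_2|=1$. Thus $f^m|_U\in\cG$, and $f^m$ preserves the $\cG$-orbit $\Sigma$. This forces $m=p$. \qed

\section{Linearization near a Torus} \label{sec:lin}
A {\sl tube} is a set $V=\{w:\Rea w\in B\}$ with $B\subset\bR^2$ open and convex. Let $\omega$ be a holomorphic $2$-form on $V$ with nonzero integral over a torus $\bT_b:=\{\Rea w=b\}$, $b\in B$. The {\sl mean} of a holomorphic function $\varphi$ on $V$, scalar or vector valued, is
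$$
\langle\varphi\rangle_\omega:=\int_{\bT_b}\varphi\,\omega\Big/\int_{\bT_b}\omega .
$$
Holomorphic $2$-forms on a surface are closed, so the mean does not depend on $b$.
\begin{lemma} \label{lem:mean}
Let $(V,\omega)$ and $(V',\omega')$ be as above. Let $G=\id+\Phi$ map $V$ into $V'$, where $\Phi:V\to\bC^2$ is holomorphic, and suppose that $G^*\omega'=\omega$. Then $\langle\varphi\circ G\rangle_\omega=\langle\varphi\rangle_{\omega'}$ for every holomorphic $\varphi$ on $V'$.
\end{lemma}
{\it Proof}.
The maps $\id+t\Phi$, $0\le t\le1$, show that the cycle $G(\bT_b)$ is homologous in $(\bC^\times)^2$ to any torus $\bT_{b'}\subset V'$. It is then homologous to it in $V'$, because $V'\hookrightarrow(\bC^\times)^2$ is a homotopy equivalence. Now integrate the closed forms $\varphi\omega'$ and $\omega'$. \qed

So the mean displacement $\langle\Phi\rangle_\omega$ is additive under composition. It is the holomorphic version of the classical rotation vector of an area preserving map of the torus. For $\gamma>0$, let $\DC(\gamma)$ be the set of $\theta\in\bR^2$ with
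$$
\operatorname{dist}(\nu_1\theta_1+\nu_2\theta_2,\bZ)\ge\gamma\,(|\nu_1|+|\nu_2|)^{-3}\qquad\mbox{for all }\nu\in\bZ^2\setminus\{0\}.
$$
The union of the sets $\DC(\gamma)$ has full measure.
\begin{proposition} \label{prop:kam}
For each $\gamma>0$ there is $\ve>0$ with the following property. Let $\theta\in\DC(\gamma)$, and let $\omega=a\,dw_1\wedge dw_2$ be holomorphic on $A_2$ with $|a-1|\le1/2$. Let $G=R_\theta+\varphi:A_1\to A_2$ be holomorphic, with
$$
G^*\omega=\omega,\qquad\langle\varphi\rangle_\omega=0,\qquad\sup|\varphi|\le\ve .
$$
Then there is a holomorphic embedding $H:A_{1/2}\to A_1$ with $G\circ H=H\circ R_\theta$.
\end{proposition}
{\it Proof}.
We run the Newton scheme of Arnold \cite{Arnold}, using Lemma \ref{lem:mean} to control the constant terms. Put $r_n:=\frac12+2^{-n-1}$ and $d_n:=(r_n-r_{n+1})/5$. Constants $C$ depend only on $\gamma$. Starting from $H_0=\id$ and $G_0=G$, we construct maps $H_n:A_{r_n}\to A_1$ and $G_n=R_\theta+\varphi_n$ on $A_{r_n}$. With $\omega_n:=H_n^*\omega$, they will satisfy $H_n\circ G_n=G\circ H_n$ near $\bT$ and
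\begin{equation} \label{eqn:ind}
\langle\varphi_n\rangle_{\omega_n}=0,\qquad\ve_n:=\sup|\varphi_n|\le2^{-13n}\ve,\qquad\|DH_n-I\|\le1/2 .
\end{equation}

Assume this up to stage $n$, and write $d=d_n$. Let $c$ be the constant Fourier coefficient of $\varphi_n$. Solving $\psi\circ R_\theta-\psi=\varphi_n-c$ by a Fourier series with no constant term, we get
$$
|\psi|,\ \|D\psi\|\le Cd^{-6}\ve_n\qquad\mbox{on }A_{r_n-d}.
$$
If $\ve$ is small, this bound is less than $d/2$ for all $n$. Then $h:=\id+\psi$ is injective on $A_{r_n-d}$, and $h(A_{r_n-2d})$ contains $A_{r_n-3d}$. So $H_{n+1}:=H_n\circ h$ and $G_{n+1}:=h^{-1}\circ G_n\circ h$ are defined on $A_{r_{n+1}}$. The bound on $DH_{n+1}$ follows from the chain rule, since $\sum_{j\le n}d_j^{-6}\ve_j\le C\ve$.

The relation $h\circ G_{n+1}=G_n\circ h$ reads
\begin{equation} \label{eqn:step}
\varphi_{n+1}+\psi\circ G_{n+1}=\psi+\varphi_n\circ h .
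\end{equation}
Near $\bT$ we have $G_{n+1}^*\omega_{n+1}=\omega_{n+1}=h^*\omega_n$. Taking means in \eqref{eqn:step} and using Lemma \ref{lem:mean} twice, we find $\langle\varphi_{n+1}\rangle_{\omega_{n+1}}=0$. Equation \eqref{eqn:step} also gives $|\varphi_{n+1}|\le Cd^{-6}\ve_n$ and
$$
\varphi_{n+1}-c=(\varphi_n\circ h-\varphi_n)-(\psi\circ G_{n+1}-\psi\circ R_\theta).
$$
Hence $|\varphi_{n+1}-c|\le Cd^{-12}\ve_n^2$ by Cauchy's estimate. The density of $\omega_{n+1}$ is bounded by an absolute constant. Its integral over $\bT$ equals that of $\omega$, which has modulus at least $2\pi^2$. So the vanishing of the mean gives $|c|\le Cd^{-12}\ve_n^2$. Therefore $\ve_{n+1}\le C2^{12n}\ve_n^2$, which yields \eqref{eqn:ind} at stage $n+1$ if $\ve$ is small.

The maps $H_n$ converge uniformly on $A_{1/2}$ to a map $H$ into $A_1$ with $G\circ H=H\circ R_\theta$. Since $H-\id$ is periodic and $\|DH-I\|\le1/2$, it is an embedding. \qed

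\section{A Degeneration of Wehler Surfaces} \label{sec:deg}
\subsection{Equations and Charts}
Fix $N$. Let $L$ be a large real number, and let $s=(s^+_{ij},s^-_{ij},s^0_{ij})$, $-1\le i,j\le1$, range over the unit polydisk $\Delta\subset\bC^{27}$. The symbol $o(1)$ refers to $L\to\infty$ with $N$ fixed, and is uniform in $s$ and in the points considered. Put
$$
P^\pm(x,y):=\sum_{i,j}p^\pm_{ij}x^iy^j,\qquad p^\pm_{ij}:=\exp(Lc^\pm_{ij}+s^\pm_{ij}),\qquad P^0(x,y):=\sum_{i,j}s^0_{ij}x^iy^j,
$$
where $c^\pm_{00}=0$, $c^\pm_{ij}=2ij$ for $ij\ne0$, and
$$
c^+_{1,0}=c^+_{0,-1}=9,\qquad c^+_{-1,0}=c^+_{0,1}=7,\qquad c^-_{\pm1,0}=c^-_{0,\pm1}=4 .
$$
Note that $c^\pm_{-j,-i}=c^\pm_{ij}$. With $M:=\exp(L^2)$, let $X_s\subset(\bP^1)^3$ be the surface of degree $(2,2,2)$ defined by $xyz\,Q=0$, where
\begin{equation} \label{eqn:Q}
Q:=zP^+(x,y)+z^{-1}P^-(x^{-1},y^{-1})+P^0(x,y)-M .
\end{equation}
The map $s\mapsto xyz\,Q$ identifies $\Delta$ with an open subset of the space of all such equations. When $X_s$ is smooth we take $\eta:=M\,dx\wedge dy/(xyz\,\partial_zQ)$. Each of the three involutions sends $\eta$ to $-\eta$.

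Suppose that $\log|x|$ and $\log|y|$ are at most $(8N+20)L$ in absolute value. The three polynomials in \eqref{eqn:Q} are then $O(e^{CL})$, with $C$ depending on $N$. So $Q=0$ has one {\sl large} root $z\in\bP^1$ with $z^{-1}=O(e^{CL}/M)$, and one {\sl small} root with $z=O(e^{CL}/M)$. Both are holomorphic in $(x,y,s)$. We define four charts $\iota_m:A_{(8N+20)L}\to X_s$, $m\in\bZ/4\bZ$, by
\begin{alignat*}{2}
\iota_0(w)&=(e^{w_1},e^{w_2},\mbox{large root}),&\qquad\iota_1(w)&=(e^{-w_1},e^{w_2},\mbox{large root}),\\
\iota_2(w)&=(e^{-w_1},e^{-w_2},\mbox{small root}),&\iota_3(w)&=(e^{w_1},e^{-w_2},\mbox{small root}).
\end{alignat*}
On $X_s$ we have $(z\partial_zQ)^2=(M-P^0)^2-4P^+P^-$, with the arguments as in \eqref{eqn:Q}. Hence
\begin{equation} \label{eqn:omega}
\iota_m^*\eta=\pm\omega_m,\qquad\omega_m=(1+o(1))\,dw_1\wedge dw_2,
\end{equation}
where $\omega_m$ is holomorphic in $(w,s)$. In the chart $\iota_0$, the map $f^2$ is $g_3\circ g_2\circ g_1\circ g_0$ wherever this is defined, where
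$$
g_m:=\iota_{m+1}^{-1}\circ\sigma_x\circ\iota_m\quad(m=0,2),\qquad g_m:=\iota_{m+1}^{-1}\circ\sigma_z\circ\sigma_y\circ\iota_m\quad(m=1,3).
$$

\subsection{Approximation by Piecewise Translations}
Table \ref{tab:int} defines closed intervals $I^\pm_j$ and step functions $v^\pm$ on their unions. The value of $v^\pm$ on $I^\pm_j$ is $v^\pm_j=c^\pm_{1,j}-c^\pm_{-1,j}$.
\begin{table}[h]
\centering
\begin{tabular}{cccc}
\hline
 & $j=-1$ & $j=0$ & $j=1$ \\ \hline
$I^+_j$ & $(-\infty,-12]$ & $[-4,4]$ & $[10,\infty)$ \\
$v^+_j$ & $-4$ & $2$ & $4$ \\ \hline
$I^-_j$ & $(-\infty,-8]$ & $\{0\}$ & $[8,\infty)$ \\
$v^-_j$ & $-4$ & $0$ & $4$ \\ \hline
\end{tabular}
\caption{The step functions $v^\pm$.} \label{tab:int}
\end{table}

From now on the superscript $\pm$ means $+$ for $m=0,1$ and $-$ for $m=2,3$. Let $V_{m,j}$ be the tube of all $w\in A_{(8N+15)L}$ such that $\operatorname{dist}(t,I^\pm_j)<1/2$. Here $t=L^{-1}\Rea w_2$ for even $m$, and $t=L^{-1}\Rea w_1$ for odd $m$.
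\begin{lemma} \label{lem:approx}
For large $L$, the map $g_m$ is defined on $V_{m,j}$ and equals $\id+\Phi_{m,j}$ there, where $\Phi_{m,j}:V_{m,j}\times\Delta\to\bC^2$ is holomorphic and
\begin{equation} \label{eqn:Phi}
\Phi_{m,j}=
\begin{cases}
\big(Lv^\pm_j+s^\pm_{1,j}-s^\pm_{-1,j},\ 0\big)+o(1)&(m=0,2),\\[1mm]
\big(0,\ -Lv^\pm_j+s^\pm_{-j,1}-s^\pm_{-j,-1}\big)+o(1)&(m=1,3).
\end{cases}
\end{equation}
If $X_s$ is smooth, then $g_m^*\omega_{m+1}=\omega_m$.
\end{lemma}
{\it Proof}.
For $i=1$ and $i=-1$, the triples $(c^+_{il}+lt)_{l=-1,0,1}$ are
$$
(-2-t,\ 9,\ 2+t)\qquad\mbox{and}\qquad(2-t,\ 7,\ t-2).
$$
The triples for $c^-$ are the same, with middle entries $4$. If $\operatorname{dist}(t,I^\pm_j)<1/2$, then in both triples the entry $l=j$ exceeds the other two by at least $1/2$. For even $m$ this gives
\begin{equation} \label{eqn:dom}
\sum_lp^\pm_{il}e^{lw_2}=p^\pm_{ij}e^{jw_2}\big(1+O(e^{-L/2})\big)\qquad\mbox{on }V_{m,j},\quad i=1,-1,
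\end{equation}
and these sums have modulus at least $1$.

Take $m=0$, and regard $z^{-1}Q$ as a Laurent polynomial in $x$, with $y$ and $z$ fixed. The term $M/z$ affects only its constant coefficient. Its coefficients of $x$ and $x^{-1}$ are the sums \eqref{eqn:dom}, up to errors $O(e^{CL}/M)$. Its two roots are $e^{w_1}$ and $e^{-w_1'}$, where $w'=g_0(w)$. The formula for their product gives
$$
w_2'=w_2,\qquad e^{w_1'-w_1}=(1+o(1))\,p^+_{1,j}/p^+_{-1,j}.
$$
Taking the principal logarithm of the factor $1+o(1)$ gives \eqref{eqn:Phi}. The point $w'$ lies in $A_{(8N+20)L}$ and $z$ is unchanged, so the image does lie in the chart $\iota_1$.

For $m=1$, the same argument in the variable $y$ gives $w_1'=w_1$ and
$$
e^{w_2'-w_2}=(1+o(1))\sum_lp^+_{-l,1}e^{lw_1}\Big/\sum_lp^+_{-l,-1}e^{lw_1}.
$$
Since $c^+_{-l,-i}=c^+_{il}$, the terms $l=j$ dominate again. The map $\sigma_z$ only replaces the large root by the small one. The cases $m=2,3$ follow on replacing $(x,y,z)$ by $(x^{-1},y^{-1},z^{-1})$ and $P^+$ by $P^-$. These formulas define $\Phi_{m,j}$ holomorphically for all $s\in\Delta$.

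Finally, $g_m^*\omega_{m+1}=\pm\omega_m$ by \eqref{eqn:omega}. The sign is $+$ because $g_m$ is close to a translation. \qed

After rescaling by $L$, the real parts of the maps $g_m$ are therefore close to the following partially defined maps of $\bR^2$:
$$
\tau_m(q_1,q_2):=\begin{cases}(q_1+v^\pm(q_2),\ q_2)&(m=0,2),\\ (q_1,\ q_2-v^\pm(q_1))&(m=1,3).\end{cases}
$$
A {\sl round} consists of the four steps $\tau_0,\tau_1,\tau_2,\tau_3$ in this order. A step $\tau_m$ has {\sl type} $(m,j)$ if the argument of $v^\pm$ lies in $I^\pm_j$.
\begin{lemma} \label{lem:orbit}
For every $k\ge1$, the orbit of $(8k,4)$ is defined at all steps and stays in $[-8k-8,8k+8]^2$. Its period is exactly $4k+5$ rounds.
\end{lemma}
{\it Proof}.
The orbit is listed in Table \ref{tab:orbit}, where $n=8k$. The eight rounds written out in full are read off from Table \ref{tab:int}, using only $n\ge8$. In each of the four straight stretches, the signs of the coordinates do not change. The arguments of $v^+$ have absolute value at least $12$ there, and those of $v^-$ at least $8$. So each step adds $\pm4$ as indicated.

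The last stretch ends at $(n,4)$, and no earlier round does. The number of rounds is $8+3(k-1)+k=4k+5$. \qed
\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\hline
start & after $\tau_0$ & after $\tau_1$ & after $\tau_2$ & after $\tau_3$ \\ \hline
$(n,4)$ & $(n+2,4)$ & $(n+2,0)$ & $(n+2,0)$ & $(n+2,-4)$ \\
$(n+2,-4)$ & $(n+4,-4)$ & $(n+4,-8)$ & $(n,-8)$ & $(n,-12)$ \\
\multicolumn{5}{c}{$k-1$ straight rounds, each adding $(-8,-8)$} \\ \hline
$(8,-n-4)$ & $(4,-n-4)$ & $(4,-n-6)$ & $(0,-n-6)$ & $(0,-n-6)$ \\
$(0,-n-6)$ & $(-4,-n-6)$ & $(-4,-n-8)$ & $(-8,-n-8)$ & $(-8,-n-4)$ \\
\multicolumn{5}{c}{$k$ straight rounds, each adding $(-8,8)$} \\ \hline
$(-n-8,-4)$ & $(-n-6,-4)$ & $(-n-6,0)$ & $(-n-6,0)$ & $(-n-6,4)$ \\
$(-n-6,4)$ & $(-n-4,4)$ & $(-n-4,8)$ & $(-n,8)$ & $(-n,12)$ \\
\multicolumn{5}{c}{$k-1$ straight rounds, each adding $(8,8)$} \\ \hline
$(-8,n+4)$ & $(-4,n+4)$ & $(-4,n+2)$ & $(0,n+2)$ & $(0,n+2)$ \\
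$(0,n+2)$ & $(4,n+2)$ & $(4,n)$ & $(8,n)$ & $(8,n-4)$ \\
\multicolumn{5}{c}{$k-1$ straight rounds, each adding $(8,-8)$} \\ \hline
\end{tabular}
\caption{The $k$-th periodic orbit, with $n=8k$.} \label{tab:orbit}
\end{table}

\section{Periodic Cycles of Herman Rings} \label{sec:pc}
Put $\mu_{m,j}(s):=\langle\Phi_{m,j}\rangle_{\omega_m}\in\bC^2$. This is a holomorphic function on $\Delta$, and by \eqref{eqn:omega} it has the asymptotic form \eqref{eqn:Phi}. It depends only on the type $(m,j)$, and not on the place where an orbit visits $V_{m,j}$. Let $\rho_k(s)$ be the sum of the $\mu_{m,j}(s)$ over the types of all $4(4k+5)$ steps of the $k$-th orbit.
\begin{lemma} \label{lem:rho}
There are holomorphic maps $\rho',\rho'':\Delta\to\bC^2$ such that
\begin{equation} \label{eqn:rho}
\rho_k=\rho'+k\rho''\qquad\mbox{for all }k\ge1 .
\end{equation}
As $L\to\infty$, the map $\rho:=(\rho',\rho'')$ converges uniformly on $\Delta$ to a surjective linear map $\ell=(\ell',\ell''):\bC^{27}\to\bC^4$.
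\end{lemma}
{\it Proof}.
The types of the steps in the eight full rows of Table \ref{tab:orbit} do not depend on $k$. Passing from $k$ to $k+1$ adds one straight round in each quadrant. So \eqref{eqn:rho} holds with
$$
\rho'':=2\sum_{m=0}^3(\mu_{m,1}+\mu_{m,-1}),\qquad\rho':=\rho_1-\rho''.
$$
Since the orbits are closed, the terms proportional to $L$ cancel in every $\rho_k$, hence in $\rho'$ and $\rho''$. By \eqref{eqn:Phi}, the map $\rho$ converges to a linear map $\ell$, with
$$
\ell''(s)=2\sum_{i,j=\pm1}(s^+_{ij}+s^-_{ij})\,(i,j).
$$
This is onto $\bC^2$ and does not involve $s^+_{1,0}$ or $s^+_{0,1}$. Each of the types $(0,0)$ and $(1,0)$ occurs four times in the table. So the coefficients of $s^+_{1,0}$ and $s^+_{0,1}$ in $\ell'$ are $(4,0)$ and $(0,4)$. Hence $\ell$ is surjective. \qed

{\it Proof of Theorem $\ref{thm:main1}$}.
We divide the proof into three steps.

{\bf Step 1: choice of the surfaces}.
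By Lemma \ref{lem:rho}, Cauchy's estimate and the inverse function theorem, there is a ball $B\subset\bC^4$ about $0$ such that, for all large $L$, the map $\rho$ is a submersion on $\frac12\Delta$ and $\rho(\frac12\Delta)\supset B$. Choose $\gamma>0$ so small that
$$
\cD:=\{\,2\pi\ri(\theta',\theta'')\in B:\ \theta',\theta''\in\bR^2,\ \ \theta'+k\theta''\in\DC(\gamma)\mbox{ for }1\le k\le N\,\}
$$
has positive measure in $(\ri\bR)^4$. Neither $\gamma$ nor $\cD$ depends on $L$. The set $\cS:=\frac12\Delta\cap\rho^{-1}((\ri\bR)^4)$ is a real analytic submanifold of real codimension $4$, and $\cS\cap\rho^{-1}(\cD)$ has positive measure in it.

By the theorems of Bertini and Noether--Lefschetz, the following holds for $s$ outside a countable union of proper analytic subsets of $\Delta$. The surface $X_s$ is smooth, and its Picard group is generated by the three fiber classes $h_1,h_2,h_3$, which satisfy $h_i^2=0$ and $h_i\cdot h_j=2$ for $i\ne j$. Then $f$ has entropy $\log(9+4\sqrt5)$. Also all self-intersection numbers are divisible by $4$, so $E=\emptyset$.

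In suitable local holomorphic coordinates $\cS$ is $(\ri\bR)^4\times\bC^{23}$, so it meets each proper analytic subset in a null set. We discard these null sets, and let $s$ be any remaining point of $\cS\cap\rho^{-1}(\cD)$. By \eqref{eqn:rho},
$$
\rho_k(s)=2\pi\ri\,\theta^{(k)}\quad\mbox{with}\quad\theta^{(k)}\in\DC(\gamma),\qquad1\le k\le N.
$$

{\bf Step 2: the return maps}.
Fix $k\le N$, and let $W_k:=L(8k,4)+A_1$. Apply $g_0,g_1,g_2,g_3,g_0,\dots$ to $W_k$, for $4(4k+5)$ steps in all. By \eqref{eqn:Phi}, each step moves $\Rea w$ by $L$ times the corresponding step of Table \ref{tab:orbit}, with an error of at most $3$. For large $L$ we have $1+12(4N+5)<L/2$. By induction, before each step the image of $W_k$ lies in $V_{m,j}$, where $(m,j)$ is the type of that step.

The composite $G_k$ is thus defined on $W_k$. It represents $f^{8k+10}$ in the chart $\iota_0$ and preserves $\omega_0$. Its displacement $G_k-\id$ is a sum of terms $\Phi_{m,j}\circ g$, one for each step, where $g:W_k\to V_{m,j}$ is the composite of the preceding steps. Since $g^*\omega_m=\omega_0$, Lemma \ref{lem:mean} shows that such a term has mean exactly $\mu_{m,j}(s)$. By \eqref{eqn:Phi} it differs from this mean by $o(1)$. Therefore
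$$
G_k=R_{\theta^{(k)}}+\varphi_k,\qquad\langle\varphi_k\rangle_{\omega_0}=0,\qquad\sup_{W_k}|\varphi_k|=o(1).
$$
The last estimate is uniform in $s$, and $\gamma$ is independent of $L$. So we may fix $L$ so large that Proposition \ref{prop:kam}, translated by $L(8k,4)$, applies for all $k\le N$ and all $s$ chosen in Step 1. We obtain holomorphic embeddings
$$
H_k:A_{1/2}\to\iota_0(W_k)\subset X_s,\qquad f^{8k+10}\circ H_k=H_k\circ R_{\theta^{(k)}} .
$$

{\bf Step 3: the periods}.
Put $\Sigma_k:=H_k(\bT)$, and let $0<n<8k+10$. If $n$ is odd, then $|z|<1$ on $f^n(\Sigma_k)$, while $|z|>1$ on $\Sigma_k$. If $n$ is even, then $f^n(\Sigma_k)$ lies in the chart $\iota_0$. On it, $L^{-1}\Rea w$ is at distance less than $1/2$ from an integer point, and this point differs from $(8k,4)$ by Lemma \ref{lem:orbit}. In both cases $f^n(\Sigma_k)\cap\Sigma_k=\emptyset$.

Since $E=\emptyset$ and $(f^2)^*\eta=\eta$, Proposition \ref{prop:ring} shows that $\Sigma_k$ lies in a Herman ring $U_k$ of exact period $8k+10$. This holds for $k=1,\dots,N$ on the same surface $X_s$. \qed

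\begin{thebibliography}{99}
\bibitem{Arnold} V.~I.~Arnold, Small denominators I. Mapping the circle onto itself, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 25} (1961).
\bibitem{BBD} D.~E.~Barrett, E.~Bedford and J.~Dadok, $\bT^n$-actions on holomorphically separable complex manifolds, Math. Z. {\bf 202} (1989).
\bibitem{BK} E.~Bedford and K.~Kim, Dynamics of rational surface automorphisms: rotation domains, Amer. J. Math. {\bf 134} (2012).
\bibitem{BS} E.~Bedford and J.~Smillie, Polynomial diffeomorphisms of $\bC^2$. III, Math. Ann. {\bf 294} (1992).
\bibitem{Cantat} S.~Cantat, Dynamique des automorphismes des surfaces K3, Acta Math. {\bf 187} (2001).
\bibitem{CD} S.~Cantat and C.~Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy, J. Eur. Math. Soc. {\bf 22} (2020); arXiv:1410.1202.
\bibitem{Cao} J.~Cao, Dynamics on projective K3 surfaces: Herman rings, arXiv:2609.38013.
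\bibitem{DS} T.-C.~Dinh and N.~Sibony, Green currents for holomorphic automorphisms of compact K\"ahler manifolds, J. Amer. Math. Soc. {\bf 18} (2005).
\bibitem{Elencwajg} G.~Elencwajg, Pseudo-convexit\'e locale dans les vari\'et\'es k\"ahl\'eriennes, Ann. Inst. Fourier {\bf 25} (1975).
\bibitem{Filip} S.~Filip, Tropical dynamics of area-preserving maps, J. Mod. Dyn. {\bf 14} (2019).
\bibitem{FS} J.~E.~Forn{\ae}ss and N.~Sibony, Complex dynamics in higher dimension II, Ann. of Math. Stud. {\bf 137} (1995).
\bibitem{FM} S.~Friedland and J.~Milnor, Dynamical properties of plane polynomial automorphisms, Ergodic Theory Dynam. Systems {\bf 9} (1989).
\bibitem{Huybrechts} D.~Huybrechts, {\it Lectures on K3 Surfaces}, Cambridge Univ. Press, 2016.
\bibitem{Iwasaki} K.~Iwasaki, Equivariant linearization and rotation domains on K3 surfaces, arXiv:2510.16303.
\bibitem{IT} K.~Iwasaki and Y.~Takada, K3 surfaces, Picard numbers and Siegel disks, arXiv:2111.03787.
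\bibitem{Kobayashi} S.~Kobayashi, {\it Hyperbolic Complex Spaces}, Springer, 1998.
\bibitem{McMullen} C.~T.~McMullen, Dynamics on K3 surfaces: Salem numbers and Siegel disks, J. Reine Angew. Math. {\bf 545} (2002).
\bibitem{Moncet1} A.~Moncet, Real versus complex volumes on real algebraic surfaces, Int. Math. Res. Not. (2012).
\bibitem{Moncet2} A.~Moncet, Sur la dynamique des diff\'eomorphismes birationnels des surfaces alg\'ebriques r\'eelles: ensemble de Fatou et lieu r\'eel (2013).
\bibitem{Oguiso} K.~Oguiso, The third smallest Salem number in automorphisms of K3 surfaces, arXiv:0905.2396.
\bibitem{Shishikura} M.~Shishikura, On the quasiconformal surgery of rational functions, Ann. Sci. \'Ecole Norm. Sup. {\bf 20} (1987).
\bibitem{Tosatti} V.~Tosatti, Ricci-flat metrics and dynamics on K3 surfaces, arXiv:2003.06976.
\end{thebibliography}
\end{document}
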